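# Limit Theorems for Persistent Homology of Multiparameter Complex Processes over Arbitrary Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hino and Kanazawa proved laws of large numbers for the persistent Betti numbers and persistence diagrams of multiparameter complex processes in characteristic zero. We show that the same limits hold over all fields simultaneously. This follows from two estimates valid for all parameters: changing the field alters a persistent Betti number by a negligible fraction of the number of simplices, and Betti numbers over all fields decay exponentially in the mean degree. For the Linial–Meshulam complex we deduce the conjecture of Linial and Peled that the threshold for top homology does not depend on the coefficients. The Łuczak–Peled conjecture on the absence of torsion is shown to hold below this threshold and to fail at every constant mean degree above it. For random flag complexes we locate the vanishing threshold for integral homology up to a constant factor.

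## 1. Introduction

The Linial–Meshulam complex [14, 18] and the random flag complex [9] are two standard extensions of the Erdős–Rényi graph to higher dimensions. Both belong to the multiparameter family of Costa and Farber [3]. Letting the parameters increase with time produces a filtration, whose persistent homology records when cycles are created and when they are filled.

For graphs the coefficient field plays no role. In higher dimensions it does, and the precise results in the sparse regime have been confined to characteristic zero because they are obtained from Laplacian spectra. Linial and Peled [15] found the limiting real Betti numbers of the Linial–Meshulam complex and the threshold for its top homology. They conjectured that this threshold is the same for all coefficient rings. Kanazawa [12] extended their limit theorem to the multiparameter model, and Mészáros [20] treated the real persistent homology of a variant of the Linial–Meshulam process. Hino and Kanazawa [7] then obtained the limits of persistent Betti numbers and persistence diagrams for general multiparameter processes, again in characteristic zero.

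In this paper we remove the restriction on the field from the three main theorems of [7]. Our estimates are uniform over all characteristics, so they also give information about integral homology. All homology groups are reduced.

### 1.1. Multiparameter Complex Processes

Fix distribution functions $p_0,p_1,\dots$ on $[0,\infty]$. Give the nonempty subsets $\rho$ of $[n]$ independent weights $w_\rho$ with $\mathbb P(w_\rho\le t)=p_{\dim\rho}(t)$, and let
$$X_n(t)=\{\sigma\subset[n] : w_\rho\le t\text{ for all nonempty }\rho\subset\sigma\}.$$
This is the multiparameter complex process of [6]. For $k\ge-1$ define the following functions of $t$:
$$q_k=\prod_{j=0}^{k}p_j^{\binom{k+1}{j+1}},\qquad r_k=\prod_{j=0}^{k+1}p_j^{\binom{k+1}{j}},\qquad N_k=\binom n{k+1}q_k .$$
Then $q_{k+1}=q_kr_k$ and $p_0=r_{-1}\ge r_0\ge r_1\ge\cdots$. The number $f_k$ of $k$-simplices has mean $N_k$, and $nr_k$ is essentially their mean degree.

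For finite complexes $K\subset X$, let $\beta_k^{\mathbb F}(K\subset X)$ be the rank of $H_k(K;\mathbb F)\to H_k(X;\mathbb F)$. It depends only on the characteristic of $\mathbb F$. We write $\beta_k^{\mathbb F}(X)$ when $K=X$, and set
$$\beta_k^*(X)=\max_{\mathbb F}\beta_k^{\mathbb F}(X).$$

Let $k\ge0$, and suppose that $0\le s_n\le t_n<\infty$ satisfy
$$N_k(t_n)\to\infty,\qquad nr_k(t_n)\to c\in(0,\infty),\qquad \frac{p_j(s_n)}{p_j(t_n)}\to\theta_j\quad(0\le j\le k+1).\tag{1.1}$$
Theorem 1.1 of [7] states that
$$\frac{\beta_k^{\mathbb Q}(X_n(s_n)\subset X_n(t_n))}{N_k(t_n)}\longrightarrow h_k(c)-h_k(c,\boldsymbol\theta)\quad\text{in }L^p,\ 1\le p<\infty.\tag{1.2}$$
The two constants are the explicit finite-dimensional maxima [7, (1.2) and (1.6)]. We shall not need their form.

### 1.2. Main Results

#### Persistent Betti numbers

Our first result compares different fields. It assumes nothing about the degrees or the convergence of the parameters.

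**Theorem 1.1.** *For each $k\ge0$ there are $C,\varepsilon>0$, depending only on $k$, with the following property. Let $n$, $(p_j)$ and $0\le s\le t<\infty$ be such that $N:=N_k(t)\ge2$, and write $\beta^{\mathbb F}=\beta_k^{\mathbb F}(X_n(s)\subset X_n(t))$. Then*
$$\sup_{\mathbb F}\,\mathbb E\bigl|\beta^{\mathbb F}-\beta^{\mathbb Q}\bigr|\le CN^{1-\varepsilon}
\qquad\text{and}\qquad
\mathbb E\max_{\mathbb F}\bigl|\beta^{\mathbb F}-\beta^{\mathbb Q}\bigr|\le\frac{CN}{\log N}.$$

Together with (1.2), this gives the law of large numbers over every field. The field may depend on $n$ and even on the realization.

**Theorem 1.2.** *Under (1.1), for every $p\in[1,\infty)$,*
$$\max_{\mathbb F}\left|\frac{\beta_k^{\mathbb F}(X_n(s_n)\subset X_n(t_n))}{N_k(t_n)}-\bigl(h_k(c)-h_k(c,\boldsymbol\theta)\bigr)\right|\longrightarrow0\quad\text{in }L^p.$$

#### Betti numbers at large degree

In characteristic zero, [6, Theorem 3.6] bounds the expected Betti number by $N_k$ times any negative power of $nr_k$. We obtain exponential decay for all fields at once.

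**Theorem 1.3.** *For each $k\ge-1$ there is $C_k$ such that, for all $n$, $(p_j)$ and $t$,*
$$\mathbb E\,\beta_k^*(X_n(t))\le C_k\,n^{k+1}q_k(t)\exp\bigl(-8^{-k-1}\,nr_k(t)\bigr).$$

#### Persistence diagrams

Fix $k\ge0$. Following [7], put
$$T_n(x)=\inf\{t\in[0,\infty]:r_k(t)>x/n\},\qquad \tilde X_n(x)=X_n(T_n(x)),$$
where $\inf\emptyset=\infty$ and $X_n(\infty)$ is the full simplex. The hypotheses of [7] are the following.

- **(C1)** $M_n:=N_k(T_n(1))\to\infty$.
- **(C2)** $r_k(0)=0$, and $r_k$ is continuous on some interval $[0,t_0]$ with $r_k(t_0)>0$.
- **(C3)** $p_j(T_n(x))/p_j(T_n(y))$ converges whenever $0<x<y$ and $0\le j\le k+1$.

Let $\mathsf D_{k,n}^{\mathbb F}$ be the $k$th persistence diagram of $\tilde X_n$ over $\mathbb F$, viewed as a counting measure and divided by $M_n$. All deaths occur by time $n$, so this is a measure on $\Delta=\{(x,y):0\le x<y<\infty\}$.

Write $Q(x,y)=[0,x]\times(y,\infty)$. By [7, Theorems 1.3 and 1.4, and (6.3)], there is a finite deterministic measure $\mathsf D_k$ on $\Delta$ such that
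$$\mathsf D_{k,n}^{\mathbb Q}(Q(x,y))\longrightarrow\mathsf D_k(Q(x,y))\quad\text{in }L^1,\qquad 0<x<y.\tag{1.3}$$

**Theorem 1.4.** *Assume (C1)–(C3). There is $\alpha>0$, depending on $k$ and $(p_j)$, such that the following holds. Let $0\le\gamma<1$ and $0\le b<\alpha(1-\gamma)$, and let $f:\Delta\to\mathbb R$ be continuous with*
$$|f(x,y)|\le Ce^{by}\bigl(1+(y-x)^{-\gamma}\bigr).$$
*Then $f$ is $\mathsf D_k$-integrable, and*
$$\mathbb E\max_{\mathbb F}\left|\int f\,d\mathsf D_{k,n}^{\mathbb F}-\int f\,d\mathsf D_k\right|\longrightarrow0 .$$

This extends [7, Theorems 1.3 and 1.4] to all fields and replaces polynomial by exponential growth. In particular, along any sequence of fields the diagrams converge weakly in probability, and their $p$th total persistence converges in $L^1$ for $p>-1$.

### 1.3. Typical Examples

#### The Linial–Meshulam complex

Let $d\ge2$. Let $Y(c)$ have the complete $(d-1)$-skeleton on $[n]$ and contain each $d$-simplex independently with probability $c/n$. Theorem 1.2 and Euler's formula show that $\beta_{d-1}^{\mathbb F}(Y(c))/\binom nd$ and $\beta_d^{\mathbb F}(Y(c))/\binom nd$ have the same limits over every field as over $\mathbb Q$.

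Call the boundary of a $(d+1)$-simplex a *sphere*. Linial and Peled [15, Theorems 1.1 and 1.2] found a constant $c_d^*$ such that, with high probability (w.h.p.), $H_d(Y(c);\mathbb Q)$ is spanned by spheres if $c<c_d^*$ and has dimension of order $n^d$ if $c>c_d^*$. Łuczak and Peled [16] conjectured that $H_{d-1}(Y(c);\mathbb Z)$ is w.h.p. torsion-free whenever $c=c(n)$ stays away from $c_d^*$.

**Theorem 1.5.** *Fix $d\ge2$ and $c>0$.*

1. *If $c<c_d^*$, then w.h.p. $H_{d-1}(Y(c);\mathbb Z)$ is torsion-free and, for every abelian group $G$, every element of $H_d(Y(c);G)$ is a $G$-combination of spheres.*
2. *If $c>c_d^*$, then $H_{d-1}(Y(c);\mathbb Z)$ has an element of order two with probability bounded away from zero as $n\to\infty$.*

Part (1) proves the conjecture of Linial and Peled, and the subcritical half of the conjecture of Łuczak and Peled. Part (2) disproves the other half. It also shows that the agreement between fields in Theorem 1.1 need not be exact with high probability.

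#### The random flag complex

Theorem 1.3 has the following consequence.

**Corollary 1.6.** *If $nr_k(t)\ge(k+2)8^{k+1}\log n$, then with probability $1-O(1/n)$ we have $H_i(X_n(t);\mathbb Z)=0$ for all $i\le k$.*

*Proof.* Since $r_i\ge r_k$, we have $\mathbb E\beta_i^*=O(1/n)$ for $i\le k$. If $\beta_i^*=0$, then $H_i(X_n(t);\mathbb Z)\otimes\mathbb F_\ell=0$ for every prime $\ell$, so this finitely generated group vanishes. ∎

For the flag complex with edge probability $p$ we have $r_k=p^{k+1}$. The corollary therefore matches Kahle's rational threshold $np^{k+1}\sim(k/2+1)\log n$ [10] up to a constant factor. To our knowledge, integral vanishing was previously known only for $p$ at least about $n^{-1/(2k+1)}$ [9]. The sharp threshold over $\mathbb F_2$ is known for $k=1$ [4].

Now let $k\ge3$ and $p=n^{-z}$ with $1/(k+1)<z<1/k$. W.h.p. the complex is simply connected, because $z<1/3$ [9], and collapses to dimension at most $k$, because $z>1/(k+1)$ [17]. By Corollary 1.6 in degree $k-1$ and the Hurewicz theorem, it is then homotopy equivalent to a wedge of $k$-spheres. This is the power-law case of Kahle's bouquet-of-spheres conjecture.

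We do not claim that the rates in Theorem 1.1 or the constant $8^{-k-1}$ are optimal. Theorem 1.5 leaves open the cases $c=c_d^*$ and $c\to\infty$; for $c$ of order $\log n$ see [16, 22].

### 1.4. Proof Strategy and Related Work

To prove Theorem 1.1, we replace the rows of a boundary matrix one at a time by rows of indeterminates, in the manner of Lindeberg. The final matrix has a rank that does not depend on the field. A replacement raises the rank only if the columns met by that row satisfy a particular linear relation, and we make such relations rare by *pinning*, that is, by deleting a few random columns.

Pinning goes back to Montanari [21]. Coja-Oghlan, Ergür, Gao, Hetterich and Rolvien [2] used it to show that the asymptotic rank of a sparse random matrix with given degrees depends neither on the field nor on the nonzero entries. The matching upper bound on the rank appears in Lelarge [13]. Those results concern rows with essentially independent random supports, whereas in a flag complex all rows are determined by the graph. We handle this dependence by pinning correlated sets of columns that imitate the link of a vertex.

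For Theorem 1.3 we add vertices one at a time. A homological version of the cone construction shows that each vertex kills, on average, a fraction $r_k$ of the existing homology, up to errors bounded by Betti numbers of links in lower degrees. In both theorems large primes are controlled by Hadamard's inequality, as in [8, 11, 16].

The deduction of Theorem 1.4 follows the scheme of [7] and uses its counting estimates. For Theorem 1.5(1) we use the absence of small cores [1], as Linial and Peled did over $\mathbb R$. Part (2) uses Möbius bands. Related small mod 2 cocycles were used by Mészáros [19] for determinantal hypertrees.

### Organization of the paper

Section 2 collects facts about ranks and links. Sections 3 and 4 contain the two main estimates. Sections 5, 6 and 7 treat persistent Betti numbers, persistence diagrams and the Linial–Meshulam complex. The tail estimates for diagrams are proved in Appendix A.

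## 2. Preliminaries

### 2.1. Persistent Betti Numbers and Ranks

For $K\subset X$, let $A_k(X,K)$ be the matrix of incidence signs whose rows are the $(k+1)$-simplices of $X$ and whose columns are the $k$-simplices of $X$ not in $K$. Let $A_k(X)$ be the same matrix with all $k$-simplices of $X$ as columns. Over any field,
$$\beta_k(K\subset X)=f_k(K)-\operatorname{rank}A_{k-1}(K)-\operatorname{rank}A_k(X)+\operatorname{rank}A_k(X,K);\tag{2.1}$$
compare [7, Lemma 2.2]. Indeed, the left side equals $\dim Z_k(K)-\dim(B_k(X)\cap C_k(K))$, and the last space is the kernel of the projection of $B_k(X)$ onto the coordinates outside $K$.

For an integer matrix $A$ and a prime $\ell$, put
$$\operatorname{def}_\ell A=\operatorname{rank}_{\mathbb Q}A-\operatorname{rank}_{\mathbb F_\ell}A\ge0 .$$

**Lemma 2.1.** *If $A$ has entries in $\{0,\pm1\}$ and at most $m$ nonzero entries in each row, then*
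$$\sum_\ell(\operatorname{def}_\ell A)\log\ell\le\tfrac12(\log m)\operatorname{rank}_{\mathbb Q}A .$$

*Proof.* Let $r=\operatorname{rank}_{\mathbb Q}A$. Exactly $\operatorname{def}_\ell A$ of the nonzero invariant factors of $A$ are divisible by $\ell$. The product of these factors divides every $r\times r$ minor. Some such minor is nonzero, and Hadamard's inequality bounds its absolute value by $m^{r/2}$. ∎

In particular, for every $\Lambda>1$,
$$\sum_\ell\operatorname{def}_\ell A\le\sum_{\ell\le\Lambda}\operatorname{def}_\ell A+\frac{\log m}{2\log\Lambda}\operatorname{rank}_{\mathbb Q}A .\tag{2.2}$$

### 2.2. Links

We allow the void complex, which has no faces and no homology. It differs from $\{\emptyset\}$, which has $\beta_{-1}=1$. Write $X[S]$ for the subcomplex induced on $S$. For $\rho\cap S=\emptyset$, let
$$\operatorname{lk}_X(\rho;S)=\{\sigma\subset S:\sigma\cup\rho\in X\}.$$
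This is void if $\rho\notin X$. For $v\notin S$ and $L=\operatorname{lk}_X(v;S)$, the sequence
$$H_k(L)\to H_k(X[S])\to H_k(X[S\cup v])\to H_{k-1}(L)\tag{2.3}$$
is exact.

Let $X=X_n(t)$ and $|\rho|=i\ge1$. Conditionally on $\rho\in X$, the complex $\operatorname{lk}_X(\rho;S)$ is a multiparameter complex on $S$ with parameters $p_m'=\prod_{l=0}^ip_{m+l}^{\binom il}$. To see this, group the weights $w_{\sigma\cup\rho'}$, $\rho'\subset\rho$, according to the nonempty set $\sigma\subset S$. The associated quantities are
$$q_m'=q_{m+i}/q_{i-1},\qquad r_m'=r_{m+i}.\tag{2.4}$$

## 3. Comparison with Generic Matrices

The *term rank* $\nu(A)$ is the largest number of nonzero entries of $A$ lying in distinct rows and columns. It bounds the rank over every field, so $\operatorname{def}_\ell A\le\nu(A)-\operatorname{rank}_{\mathbb F_\ell}A$.

**Proposition 3.1.** *Let $k\ge0$, $1\le j\le k+1$ and $s\le t$. Let $A$ be $A_k(X_n(t))$ or $A_k(X_n(t),X_n(s))$. For every field $\mathbb F$,*
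$$\mathbb E\bigl[\nu(A)-\operatorname{rank}_{\mathbb F}A\bigr]\le(k+2)N_{k+1}(t)\sqrt{2\tbinom{k+1}jp_j(t)}.$$

*Proof.* Write $X=X_n(t)$, $B=(k+2)N_{k+1}(t)$ and $\kappa=\binom{k+1}jp_j(t)$. If $\kappa=0$, then $A$ has no rows, so assume $\kappa>0$.

*Generic rows.* Adjoin to $\mathbb F$ an indeterminate $x_{\tau\sigma}$ for each $(k+1)$-simplex $\tau\subset[n]$ and each facet $\sigma$ of $\tau$. We work in the vector space over this larger field with basis $(e_\sigma)$, indexed by all $k$-simplices on $[n]$. Extend $A$ by zeros, and set
$$a_\tau=\sum_\sigma A_{\tau\sigma}e_\sigma,\qquad a_\tau'=\sum_\sigma x_{\tau\sigma}A_{\tau\sigma}e_\sigma .$$
Both vectors depend only on the weights of faces of $\tau$. The span $V$ of the $a_\tau$ has dimension $\operatorname{rank}_{\mathbb F}A$. The span $V'$ of the $a'_\tau$ has dimension $\nu(A)$, because different terms of a minor carry different monomials.

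*Pinning.* Let $\mathcal R_1,\mathcal R_2,\dots$ be independent random families of $j$-element subsets of $[n]$, independent of the weights. Each family contains each such set independently with probability $p_j(t)$. For a family $\mathcal R$, let $E(\mathcal R)$ be the span of those $e_\sigma$ for which $\sigma$ contains a member of $\mathcal R$. Put
$$E_u=E(\mathcal R_1)+\dots+E(\mathcal R_u),\qquad E_0=0 .$$
The expected number of nonzero columns of $A$ is at most $B$, and a given $e_\sigma$ lies in $E_u$ with probability at most $u\kappa$. Passing to the quotient by $E_u$ deletes these columns. Hence
$$\mathbb E[\dim V'-\dim V]\le u\kappa B+\mathbb E\bigl[\dim(V'+E_u)-\dim(V+E_u)\bigr].\tag{3.1}$$

*Replacement.* Order the $(k+1)$-simplices on $[n]$ deterministically, and replace $a_\tau$ by $a'_\tau$ in that order. Let $W_\tau$ be the span of the other rows at the moment when $\tau$ is treated. The step at $\tau$ raises the dimension by at most one, and it does so only if
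$$a_\tau\in W_\tau+E_u\quad\text{and}\quad a_\tau'\notin W_\tau+E_u .$$
In that case $\tau\in X$, and some facet $\sigma=\tau\setminus v$ satisfies $A_{\tau\sigma}\ne0$ and $e_\sigma\notin W_\tau+E_u$.

Fix $\tau$ and $v\in\tau$. Let $W_{\tau,v}\subset W_\tau$ be spanned by the rows whose simplices avoid $v$, and let
$$\mathcal R^*=\{\rho\subset[n]\setminus v:\ |\rho|=j,\ \rho\not\subset\sigma,\ w_{\rho\cup v}\le t\}.$$
Apply to the relation $a_\tau\in W_\tau+E_u$ the projection that annihilates all basis vectors whose simplices contain $v$. It sends $a_\tau$ to $\pm e_\sigma$, fixes $W_{\tau,v}$, and maps $E_u$ into itself.

The row of any other simplex $\tau'\in X$ containing $v$ is sent to a multiple of $e_{\tau'\setminus v}$. The set $\tau'\setminus v$ has a vertex outside $\sigma$, and any $j$-subset of it containing that vertex belongs to $\mathcal R^*$. So this row is sent into $E(\mathcal R^*)$. We conclude that
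$$\tau\in X,\qquad e_\sigma\notin W_{\tau,v}+E_u,\qquad e_\sigma\in W_{\tau,v}+E_u+E(\mathcal R^*).\tag{3.2}$$

The weights defining $\mathcal R^*$ belong to simplices that contain $v$ and are not faces of $\tau$. Thus $\mathcal R^*$ is independent of the triple $(\mathbf 1_{\{\tau\in X\}},W_{\tau,v},E_u)$. It is also stochastically dominated by $\mathcal R_{u+1}$. The probability of (3.2) is therefore at most
$$\mathbb P\bigl(\tau\in X,\ e_\sigma\notin W_{\tau,v}+E_u,\ e_\sigma\in W_{\tau,v}+E_{u+1}\bigr).$$
These events are disjoint for different $u$, so their probabilities sum to at most $q_{k+1}(t)$.

Summing over $(\tau,v)$ shows that the last term of (3.1), summed over all $u\ge0$, is at most $B$. Averaging (3.1) over $0\le u<T$ gives
$$\mathbb E[\dim V'-\dim V]\le\frac{(T-1)\kappa B}2+\frac BT .$$
The choice $T=\lceil\sqrt{2/\kappa}\rceil$ finishes the proof. ∎

## 4. Exponential Decay of Betti Numbers

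We first bound from below the homology carried by a subcomplex. The field is fixed in the following lemma.

**Lemma 4.1.** *Let $Y\subset X$ be complexes on the vertex set $U\sqcup W$. There are integers $d_\rho\ge0$ $(\rho\subset W)$, vanishing for $|\rho|>k+1$ and with sum $\beta_k(Y\subset X)$, that have the following property. For every possibly void complex $G$ on $W$, the complex $L=\{\sigma\in Y:\sigma\cap W\in G\}$ satisfies*
$$\beta_k(L\subset X)\ge\sum_{\rho\in G}d_\rho-\sum_{\rho\subset W}\beta_{k-1-|\rho|}\bigl(\operatorname{lk}_L(\rho;U)\bigr).$$

*Proof.* List the subsets $\rho_1,\rho_2,\dots$ of $W$ in order of nondecreasing size. Let $Y_i$ consist of the $\sigma\in Y$ with $\sigma\cap W\in\{\rho_1,\dots,\rho_i\}$, so that $Y_0$ is void, and put $L_i=L\cap Y_i$.

Let $V_i$ and $V_i'$ be the images of $H_k(Y_i)$ and $H_k(L_i)$ in $H_k(X)$, and set $d_{\rho_i}=\dim V_i/V_{i-1}$. These numbers do not depend on $G$. They have the stated sum, and they vanish for $|\rho_i|>k+1$.

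Let $e_i$ be the dimension of the kernel of $H_{k-1}(L_{i-1})\to H_{k-1}(L_i)$. By exactness,
$$\beta_{k-1}(L_i)-\beta_{k-1}(L_{i-1})\le\dim H_{k-1}(L_i,L_{i-1})-e_i .$$
The relative chain complex of $(L_i,L_{i-1})$ is that of $\operatorname{lk}_L(\rho_i;U)$, shifted by $|\rho_i|$. Summing over $i$ gives
$$\sum_ie_i\le\sum_{\rho\subset W}\beta_{k-1-|\rho|}(\operatorname{lk}_L(\rho;U)).\tag{4.1}$$

Suppose that $\rho_i\in G$. Then $Y_i\setminus Y_{i-1}=L_i\setminus L_{i-1}$, so $J:=H_k(Y_i,Y_{i-1})=H_k(L_i,L_{i-1})$. Let $S'\subset S\subset J$ be the images of $H_k(L_i)$ and $H_k(Y_i)$. By exactness, $S'$ has codimension $e_i$ in $J$, and $S$ is the quotient of $H_k(Y_i)$ by the image of $H_k(Y_{i-1})$.

Hence $S$ maps onto $V_i/V_{i-1}$, and the image of $S'$ is $(V_i'+V_{i-1})/V_{i-1}$. Since $V'_{i-1}\subset V_{i-1}$, we obtain
$$\dim V_i'/V_{i-1}'\ge d_{\rho_i}-e_i .$$
Sum over these $i$ and use (4.1). ∎

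*Proof of Theorem 1.3.* We use induction on $k$. For $k=-1$ the expectation equals $(1-p_0)^n\le e^{-nr_{-1}}$.

Let $k\ge0$. We may assume that $n\ge4$ and $q_k>0$. Write
$$X=X_n(t),\quad X_m=X[\{1,\dots,m\}],\quad\lambda=nr_k,\quad u=\lfloor n/4\rfloor,$$
and put $a=8^{-k}/4$ and $\mathcal E=n^{k+1}q_ke^{-a\lambda}$. Constants $C$ depend only on $k$.

Since $ur_k\ge\lambda/4-1$, the induction hypothesis and (2.4) give
$$\mathbb E\,\beta^*_{k-|\rho|}(\operatorname{lk}_X(\rho;S))\le C\,n^{-|\rho|}\,\mathcal E\qquad\text{if }1\le|\rho|\le k+1\text{ and }|S|\ge u .\tag{4.2}$$

*Step 1: one field.* Let $2u\le m_0$ and $m_0+u\le m_1\le n$. Let $\mathbb F$ be a prime field that may depend on $X_{m_0}$. We claim that
$$\mathbb E\,\beta_k^{\mathbb F}(X_{m_1})\le C\mathcal E .\tag{4.3}$$

Fix $m_0\le m<m_1$. Put $v=m+1$, $U=[u]$ and $W=[m]\setminus U$, so that $|W|\ge u$. Define
$$Y=\{\sigma\in X_m: w_{\sigma'\cup v}\le t\text{ for all }\sigma'\subset\sigma\text{ meeting }U\},$$
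$$G=\{\rho\subset W: w_{\rho'\cup v}\le t\text{ for all }\rho'\subset\rho\}.$$
The complex $L$ of Lemma 4.1 is then $\operatorname{lk}_X(v;[m])$, and $\operatorname{lk}_L(\rho;U)=\operatorname{lk}_X(\rho\cup v;U)$.

The complex $G$ is independent of $(X_m,Y,\mathbb F)$. Also, $\mathbb P(\rho\in G)=r_{|\rho|-1}\ge r_k$ for $|\rho|\le k+1$. Lemma 4.1 and (4.2) therefore yield
$$\mathbb E\,\beta_k^{\mathbb F}(L\subset X_m)\ge r_k\,\mathbb E\,\beta_k^{\mathbb F}(Y\subset X_m)-C\mathcal E/n .$$

We have $X[W]\subset Y$. Add the vertices of $U$ to $X[W]$ one at a time. By (2.3) and (4.2), the cokernel of $H_k(X[W])\to H_k(X_m)$ has expected dimension at most $C\mathcal E$. Writing $b_m=\mathbb E\beta_k^{\mathbb F}(X_m)$, we get
$$\mathbb E\beta_k^{\mathbb F}(Y\subset X_m)\ge b_m-C\mathcal E .$$

Finally, (2.3) gives $\beta_k(X_{m+1})\le\beta_k(X_m)-\beta_k(L\subset X_m)+\beta_{k-1}(L)$. Combining these estimates, and using (4.2) for the last term,
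$$b_{m+1}\le(1-r_k)b_m+C(r_k+1/n)\,\mathcal E .$$
Since $b_{m_0}\le n^{k+1}q_k$, iteration gives $b_{m_1}\le(1-r_k)^un^{k+1}q_k+C\mathcal E$. This proves (4.3).

*Step 2: all fields.* Put $I=\lceil e^{a\lambda/2}\rceil$. Let $\ell_1,\dots,\ell_I$ be the primes with the largest values of $\beta_k^{\mathbb F_\ell}(X_{3u})$, with ties resolved in favor of smaller primes. Lemma 2.1, applied to $A_k(X_{3u})$ and $A_{k-1}(X_{3u})$, gives
$$\sum_\ell\bigl(\beta_k^{\mathbb F_\ell}(X_{3u})-\beta_k^{\mathbb Q}(X_{3u})\bigr)\le Cf_k(X).$$
Every prime field other than $\mathbb F_{\ell_1},\dots,\mathbb F_{\ell_I}$ thus satisfies $\beta_k^{\mathbb F}(X_{3u})\le\beta_k^{\mathbb Q}(X_{3u})+Cf_k(X)/I$. Adding the remaining vertices by (2.3), we obtain
$$\beta_k^*(X)\le\sum_{i=1}^I\beta_k^{\mathbb F_{\ell_i}}(X)+\beta_k^{\mathbb Q}(X_{3u})+\frac{Cf_k(X)}I+\sum_{m=3u}^{n-1}\beta_{k-1}^*\bigl(\operatorname{lk}_X(m+1;[m])\bigr).$$
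Apply (4.3) with $(m_0,m_1)=(3u,n)$ to the first sum and with $(2u,3u)$ to the second term. Apply (4.2) to the last sum. The result is
$$\mathbb E\beta_k^*(X)\le CI\mathcal E+Cn^{k+1}q_k/I\le Cn^{k+1}q_ke^{-a\lambda/2},$$
and $a/2=8^{-k-1}$. ∎

## 5. Convergence of Persistent Betti Numbers

*Proof of Theorem 1.1.* Write $X=X_n(t)$ and $K=X_n(s)$. Parameters are evaluated at $t$ unless stated otherwise. Put
$$\lambda=nr_k,\qquad\mu=np_0,\qquad\eta=2^{-k-4},\qquad\varepsilon=\eta/(k+1).$$
Since $2\le N\le\mu^{k+1}$, we have $\mu>1$ and $\mu^{-\eta}\le N^{-\varepsilon}$.

Suppose first that $\lambda\ge\mu^\eta$. Every $\beta^{\mathbb F}$ lies in $[0,\beta_k^*(X)]$, and $n^{k+1}q_k\le CN$. Theorem 1.3 gives $\mathbb E\beta_k^*(X)\le CN\mu^{-\eta}$, which implies both assertions.

Now let $\lambda<\mu^\eta$. We show that each of the three matrices $A$ in (2.1) satisfies
$$\mathbb E\operatorname{def}_\ell A\le CN\mu^{-\eta}\qquad\text{for every prime }\ell .\tag{5.1}$$
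We have
$$\prod_{j=1}^{k+1}p_j^{\binom{k+1}j}=\lambda/\mu\le\mu^{-1/2},$$
and the exponents sum to less than $2^{k+1}$. So $p_j\le\mu^{-4\eta}$ for some $1\le j\le k+1$. Since $(k+2)N_{k+1}\le\lambda N$, Proposition 3.1 gives (5.1) for $A_k(X)$ and $A_k(X,K)$.

It remains to treat $A_{k-1}(K)$. For $k=0$ its rank is independent of the field, so let $k\ge1$.

- If $nr_{k-1}\ge\mu^{1/2}$, its expected rank is at most $N_{k-1}=(k+1)N/((n-k)r_{k-1})\le CN\mu^{-1/2}$.
- Otherwise $\prod_{j=1}^kp_j^{\binom kj}<\mu^{-1/2}$, so $p_j(s)\le p_j(t)\le\mu^{-4\eta}$ for some $1\le j\le k$. Proposition 3.1, in degree $k-1$ at time $s$, bounds the expected defect by $CN\mu^{-2\eta}$.

This proves (5.1), and the first assertion follows from (2.1).

All three matrices have rank at most $f_k(X)$. Thus (2.2) with $\Lambda=N^{\varepsilon/2}$ gives
$$\mathbb E\sum_\ell\operatorname{def}_\ell A\le CN^{1-\varepsilon/2}+\frac{CN}{\log N}\le\frac{CN}{\log N}.$$
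The second assertion follows from (2.1) as well. ∎

*Proof of Theorem 1.2.* Theorem 1.1 and (1.2) give convergence in $L^1$. The maximum is at most a constant plus $f_k(X_n(t_n))/N_k(t_n)$, and this ratio converges to $1$ in every $L^q$ with $q<\infty$ [7, Lemma 5.2(1)]. Interpolation gives convergence in $L^p$. ∎

## 6. Convergence of Persistence Diagrams

We use the following bounds, whose proof is postponed to Appendix A.

**Lemma 6.1.** *Assume (C1)–(C3). There are $\alpha,C>0$ such that, for all large $n$,*
$$\mathbb E\max_{\mathbb F}\mathsf D_{k,n}^{\mathbb F}(\{y>R\})\le Ce^{-\alpha R}\qquad(R\ge0),\tag{6.1}$$
$$\mathbb E\max_{\mathbb F}\mathsf D_{k,n}^{\mathbb F}(\{y\le R,\ y-x\le h\})\le Ch(1+R)^{k+1}\qquad(R\ge1,\ 0<h\le1).\tag{6.2}$$

*Proof of Theorem 1.4.* The mass of $Q(x,y)$ is $\beta_k^{\mathbb F}(\tilde X_n(x)\subset\tilde X_n(y))/M_n$. The ratio $N_k(T_n(y))/M_n$ has a finite positive limit [7, Lemma 6.2]. So Theorem 1.1 and (1.3) give
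$$\mathbb E\max_{\mathbb F}\bigl|\mathsf D_{k,n}^{\mathbb F}(Q(x,y))-\mathsf D_k(Q(x,y))\bigr|\to0,\qquad0<x<y .$$

A compactly supported continuous function on $\Delta$ is a uniform limit of step functions on rectangles lying above the diagonal. The indicators of these rectangles are finite linear combinations of quadrant indicators. By (6.1) with $R=0$, the largest total mass has bounded expectation. The theorem therefore holds for compactly supported $f$.

For general $f$, choose $\eta\in(\gamma,1)$ with $b<\alpha(1-\eta)$. Partition $\Delta$ into the cells
$$S_{ij}=\{i\le y<i+1,\ 2^{-j-1}<\min(y-x,1)\le2^{-j}\},\qquad i,j\ge0 .$$
On $S_{ij}$ we have $|f|\le Ce^{bi}2^{\gamma j}$. Lemma 6.1 gives
$$\mathbb E\max_{\mathbb F}\mathsf D_{k,n}^{\mathbb F}(S_{ij})\le C\min\{e^{-\alpha i},2^{-j}(i+2)^{k+1}\}\le Ce^{-\alpha(1-\eta)i}2^{-\eta j}(i+2)^{k+1}.$$
The product of these two bounds is summable over $(i,j)$, and finite unions of cells are relatively compact in $\Delta$.

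Given $\epsilon>0$, we can thus find a compactly supported continuous $\chi:\Delta\to[0,1]$ such that
$$\mathbb E\max_{\mathbb F}\int|f|(1-\chi)\,d\mathsf D_{k,n}^{\mathbb F}\le\epsilon$$
for all large $n$. Approximating $|f|(1-\chi)$ from below by compactly supported functions gives $\int|f|(1-\chi)\,d\mathsf D_k\le\epsilon$. Apply the compactly supported case to $f\chi$ and let $\epsilon\downarrow0$. ∎

## 7. Torsion in the Linial–Meshulam Complex

We couple the complexes $Y(c)$ monotonically in $c$ and identify each with its set of $d$-simplices.

### 7.1. Below the Threshold

A *core* is a nonempty set of $d$-simplices in which no $(d-1)$-face is covered exactly once. The support of a nonzero $d$-cycle over any field is a core. We use [1, Theorem 4.1]: for every $c'>0$ there is $\delta>0$ such that, w.h.p., every core in $Y(c')$ with at most $\delta n^d$ simplices contains a sphere.

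*Proof of Theorem 1.5(1).* Fix $c<c'<c_d^*$ and put $A=A_{d-1}(Y(c'))$. Proposition 3.1 with $j=d$ gives $\mathbb E\operatorname{def}_\ell A\le Cn^{d-1/2}$. By (2.2) with $\Lambda=n^{1/4}$,
$$\mathbb E\sum_\ell\operatorname{def}_\ell A=o(n^d).\tag{7.1}$$

Let $S$ be the union of the spheres in $Y(c')$, and let $s$ be their number. The expected number of spheres is $O(1)$, and the expected number of pairs sharing a $d$-simplex is $O(n^{-d})$. So w.h.p. all of the following hold:

- the spheres share no $d$-simplex, and $|S|\le\delta n^d/2$;
- the spheres span $H_d(Y(c');\mathbb Q)$, by [15, Theorem 1.1];
- the conclusion of [1, Theorem 4.1] holds.

Condition on such a $Y(c')$. For $Z\subset Y(c')$, put
$$g_\ell(Z)=\beta_d^{\mathbb F_\ell}(Z\cup S)-s .$$
This is nonnegative and increasing in $Z$, and $g_\ell(Y(c'))=\operatorname{def}_\ell A$.

Suppose that $g_\ell(Z)>0$. Take a cycle outside the span of the spheres, and subtract multiples of spheres so that it vanishes on one simplex of each. Its support is a core containing no sphere, so it has at least $\delta n^d/2$ simplices in $Z\setminus S$. Deleting any one of these lowers $g_\ell$ by one.

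Let $Z_\theta$ retain each simplex of $Y(c')$ independently with probability $\theta$. Russo's formula gives
$$\frac d{d\theta}\mathbb E\,g_\ell(Z_\theta)\ge\frac{\delta n^d}2\,\mathbb P(g_\ell(Z_\theta)>0).$$
The right side increases with $\theta$, and $Z_{c/c'}$ has the conditional law of $Y(c)$. Integrating over $[c/c',1]$ yields
$$\mathbb P\bigl(g_\ell(Y(c))>0\mid Y(c')\bigr)\le Cn^{-d}\operatorname{def}_\ell A .$$

Sum over $\ell$ and use (7.1). W.h.p. $g_\ell(Y(c))=0$ for every prime $\ell$. As the spheres are disjoint, $H_d(Y(c);\mathbb F)$ then has as a basis the spheres contained in $Y(c)$, for every field $\mathbb F$, and the same holds over $\mathbb Z$. Both assertions follow from the universal coefficient theorem. ∎

### 7.2. Above the Threshold

*Proof of Theorem 1.5(2).* We construct a Möbius band and show that, with probability bounded below, some copy of it lies in a mod 2 cycle but in no integral cycle.

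*Step 1: the band.* Let $m=4(d+1)+1$. Color $\mathbb Z/m$ in cyclic order by the word $0,1,\dots,d$ repeated four times, followed by the letter $1$. Consecutive vertices have different colors. Let $\tau_i$ consist of the most recent vertex of each color at or before $i$, and put
$$\sigma_i=\tau_i\setminus i=\tau_{i-1}\cap\tau_i .$$

Each vertex belongs to $\tau_l$ for $l$ in a cyclic interval of length at most $d+2<m/2$. Hence $\{l:\sigma_i\subset\tau_l\}$ is an interval. It contains neither $i-2$ nor $i+1$, because the colors of $i-1$ and $i+1$ differ from that of $i$. Thus $\sigma_i$ lies in exactly two simplices of $\mathcal M=\{\tau_1,\dots,\tau_m\}$, namely $\tau_{i-1}$ and $\tau_i$.

Orient simplices by the order of their colors. Then $\sigma_i$ has the same sign in $\partial\tau_{i-1}$ and $\partial\tau_i$.

Embed the vertices in $[n]$, and let $D$ be the set of all $d$-simplices on $[n]$ containing some $\sigma_i$. Put $z=\sum_i\partial\tau_i$ modulo $2$. Call the embedding *good* if
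$$Y(c)\cap D=\mathcal M\quad\text{and}\quad z\text{ is a mod }2\text{ boundary in }Y(c)\setminus D .$$

For a good embedding, some mod 2 cycle contains $\tau_1$. On the other hand, an integral cycle has opposite coefficients on $\tau_{i-1}$ and $\tau_i$, so it vanishes on $\mathcal M$ because $m$ is odd. Reduction $H_d(Y(c);\mathbb Z)\to H_d(Y(c);\mathbb F_2)$ is then not onto. Hence $H_{d-1}(Y(c);\mathbb Z)$ has an element of order two.

*Step 2: a filling of $z$.* Let $B$ consist of the faces of $\mathcal M$ of dimension less than $d$, other than the $\sigma_i$. Then $z$ is a cycle in $B$. Take new vertices $x_0,\dots,x_d$, with $x_j$ of color $j$. Let $F$ be the complex of all sets $\rho\cup\xi$ without repeated colors, where $\rho\in B$ and $\xi\subset\{x_0,\dots,x_d\}$.

Filter $F$ by $\rho$, as in Lemma 4.1. Each quotient is the shifted augmented chain complex of a nonempty simplex, so $F$ is acyclic. Thus $z$ bounds in $F$. Moreover, $F$ is $(d+1)$-partite and contains no $\sigma_i$.

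Let $\operatorname{sh}(Z)$ be the set of $d$-simplices whose boundary is a mod 2 boundary in $Z$. Fix $c_d^*<c_1<c$. The number $\beta_d^{\mathbb F_2}(Y(c_1))$ is w.h.p. of order $n^d$, and it is at most the number of $\tau\in Y(c_1)$ with $\tau\in\operatorname{sh}(Y(c_1)\setminus\tau)$. Taking expectations shows that $\mathbb P(\tau\in\operatorname{sh}(Y(c_1)))$ is bounded below by a positive constant.

By $d+1$ applications of Jensen's inequality, as in [5], a $(d+1)$-uniform hypergraph of density $\theta$ contains the complete $(d+1)$-partite hypergraph with parts of size $m+1$ with homomorphism density at least $\theta^{(m+1)^{d+1}}$. Take expectations and use the symmetry of the vertices. For a fixed embedding of $F$, we obtain
$$\liminf_{n\to\infty}\mathbb P\bigl(\text{all }d\text{-simplices of }F\text{ lie in }\operatorname{sh}(Y(c_1))\bigr)>0 .\tag{7.2}$$

*Step 3: removing $D$.* Fix a $d$-simplex $\tau$ of $F$, and let $\mathcal A=\{\tau\in\operatorname{sh}(Y(c_1))\}$. We claim that
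$$\mathbb P\bigl(\mathcal A\cap\{\tau\notin\operatorname{sh}(Y(c)\setminus D)\}\bigr)\to0 .\tag{7.3}$$

Fix $T$. Choose permutations $\pi_1=\mathrm{id},\pi_2,\dots,\pi_T$ of $[n]$ that fix $\tau$ pointwise and send the vertices of $\mathcal M$ outside $\tau$ to pairwise disjoint sets. Put $D_u=\pi_uD$. No $\sigma_i$ is contained in $\tau$, so the faces $\pi_u\sigma_i$ are all distinct. Hence $|D_u\cap D_{u'}|\le m^2$ for $u\ne u'$, and w.h.p. the sets $Y(c)\cap D_u$ are disjoint. Define
$$\xi_u=\mathbf 1\{\tau\notin\operatorname{sh}(Y(c)\setminus D_u)\}\,(1-c_1/c)^{|Y(c)\cap D_u|}.$$

Given $Y(c)$, the number $\xi_u$ is the probability that both $\tau\notin\operatorname{sh}(Y(c)\setminus D_u)$ and $Y(c_1)\cap D_u=\emptyset$. Each of these events excludes $\mathcal A$. They are conditionally independent when the sets $Y(c)\cap D_u$ are disjoint, and in that case $\mathbb P(\mathcal A\mid Y(c))\le\exp(-\sum_u\xi_u)$.

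By symmetry and the inequality $xe^{-x}\le1$,
$$T\,\mathbb E[\mathbf 1_{\mathcal A}\xi_1]=\mathbb E\Bigl[\mathbf 1_{\mathcal A}\sum_u\xi_u\Bigr]\le1+o(1).$$
Since $T$ is arbitrary, $\mathbb E[\mathbf 1_{\mathcal A}\xi_1]\to0$. The variable $|Y(c)\cap D|$ has mean at most $mc$, so (7.3) follows.

*Step 4: counting.* By (7.2) and (7.3), $z$ bounds in $Y(c)\setminus D$ with probability bounded below. This event is independent of $\{Y(c)\cap D=\mathcal M\}$, which has probability at least $(c/n)^m(1-c/n)^{mn}$. The number $Z$ of good embeddings therefore has expectation bounded below.

Since $i\in\tau_i$, two copies of $\mathcal M$ sharing $e$ simplices share at least $e$ vertices. Hence the number of all copies of $\mathcal M$ in $Y(c)$ has bounded second moment, and so does $Z$. The inequality $\mathbb P(Z>0)\ge(\mathbb EZ)^2/\mathbb EZ^2$ completes the proof. ∎

## Appendix A. Tail Estimates for Persistence Diagrams

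Let $\kappa(\sigma)$ be the time at which $\sigma$ enters $\tilde X_n$. Let $J(x,y)$ count the incident pairs $\sigma\subset\tau$, of dimensions $k$ and $k+1$, with $x<\kappa(\sigma)<\kappa(\tau)\le y$.

Over every field, the number of bars born and dying in $(x,y]$ is at most $J(x,y)$. This is [7, Lemma A.1], whose argument does not involve the characteristic. Indeed, let $A$ be the boundary matrix between the $(k+1)$- and $k$-simplices entering in $(x,y]$, and let $A'$ keep only the entries whose two simplices enter simultaneously. In the persistence pairing, $\operatorname{rank}A$ pairs have both members entering in $(x,y]$, and $\operatorname{rank}A'$ of these have length zero. The number of bars is therefore $\operatorname{rank}A-\operatorname{rank}A'\le J(x,y)$.

Fix $\delta>0$ with $2\delta<r_k(t_0)$. Take $n$ so large that $\delta n\ge8$ and $M_n\ge1$, and write $N(x)=N_k(T_n(x))$. We use three facts from [7] that involve no homology: Lemma 6.2(1) with (A.2), the count leading to (A.5), and (A.11).

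- **(a)** For $0<x\le2\delta n$, we have $nr_k(T_n(x))=x$ and $N(x)\le\max(1,x)^{k+1}M_n$.
- **(b)** For $0<x<y\le2\delta n$, we have $\mathbb EJ(x,y)\le(y-x)(N(y)-N(x))$.
- **(c)** For each incident pair and $0<h\le1$,
$$\mathbb P\bigl(0<\kappa(\tau)-\kappa(\sigma)\le2h,\ \kappa(\sigma)>\delta n-2h\bigr)\le Ch/n .$$

*Proof of (6.2).* A bar with $y\le R$ and $y-x\le h$ either dies by time $2h$, or is born and dies in $(ih,(i+2)h]$ for some $i\ge1$ with $ih<R$. Over every field, the number of such bars is thus at most
$$f_{k+1}(\tilde X_n(2h))+\sum_{i\ge1,\ ih<R}J(ih,(i+2)h).$$
By (a), the first term has mean at most $2hN(2h)\le ChM_n$. By (a), (b) and telescoping, the terms with $ih<\delta n$ contribute at most $Ch(1+R)^{k+1}M_n$.

Further terms occur only if $R>\delta n$, and they count each incident pair at most twice. By (c), they contribute at most $Chn^{k+1}\le ChR^{k+1}M_n$.

*Proof of (6.1).* Put $a=8^{-k-1}$. Theorem 1.3 and (a) give
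$$\mathbb E\beta_k^*(\tilde X_n(x))\le CM_nx^{k+1}e^{-ax},\qquad1\le x\le2\delta n .\tag{A.1}$$

Let $1\le l\le\delta n$ be an integer, and divide $(l,l+1]$ into $m=\lceil e^{al/2}\rceil$ equal intervals. A bar born in one of them either dies in it or is alive at its right endpoint. By (a), (b) and (A.1), the maximum over $\mathbb F$ of the number of births in $(l,l+1]$ has expectation at most
$$CM_n(l+1)^{k+1}\bigl(m^{-1}+me^{-al}\bigr)\le CM_n(l+1)^{k+1}e^{-al/2}.\tag{A.2}$$

Next, suppose that over some field a bar dies after time $\delta n$. Then $\beta_k^*(X_n(t))>0$ either at $t_*=T_n(\delta n)$ or at some $t=w_\rho\in(t_*,\infty)$ with $\dim\rho\le k+1$.

Given $w_\rho=t$, the complex $X_n(t)$ has its original law conditioned on $\{w_\rho\le t\}$. That event has probability at least $r_k(t)\ge\delta$. Theorem 1.3 and a union bound show that such a bar exists with probability at most $Cn^{2k+3}e^{-a\delta n}$. A diagram has at most $n^{k+1}$ bars, so, with $\alpha=a\delta/2$,
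$$\mathbb E\max_{\mathbb F}\mathsf D_{k,n}^{\mathbb F}(\{y>\delta n\})\le Ce^{-\alpha n}.\tag{A.3}$$

Let $1\le R\le\delta n$ be an integer. A bar with $y>R$ is alive at $R$, or is born in $(l,l+1]$ for an integer $l\in[R,\delta n]$, or dies after $\delta n$. So (A.1)–(A.3) give (6.1) for such $R$, and monotonicity extends it to all real $R\in[1,\delta n]$.

For $R>\delta n$, use (A.3) and the fact that all deaths occur by time $n$. For $R<1$, add (6.2) with $R=h=1$. This proves Lemma 6.1. ∎
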